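\documentclass{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Af}{\mathbb A}
\newcommand{\Zhat}{\hat{\ZZ}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\ML}{\operatorname{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\GZ}{\GL_2(\Zhat)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
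\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Elliptic curves with uniformly large adelic Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To an open subgroup $G\subseteq\GZ$ we attach a finite exponential sum $\varepsilon(G)$. When $\varepsilon(G)\ne1$, we answer Serre's uniformity question for the non-CM elliptic curves $E/\QQ(j_E)$ that have Galois image in $G$ and no isogenous conjugates. The result is unconditional, and it includes the nonsplit Cartan case. The bound on the exceptional primes is polynomial in the degree of $j_E$. We also prove uniform surjectivity for $\QQ$-curves over a real quadratic field, unless their degree is a prime that does not split.
\end{abstract}

\section{Introduction}
Let $K$ be a number field with absolute Galois group $G_K$, and let $E/K$ be an elliptic curve without complex multiplication. Its torsion points carry the representations
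\[
\rho_{E,p}\colon G_K\to\GL_2(\FF_p),\qquad \rho_E\colon G_K\to\GZ .
\]
The image of $\rho_E$ has finite index by \cite{Se72}. Greicius \cite{Gr} gave a criterion for the index to be $1$, and found an example over a cubic field. The hard part of his criterion is to control $\rho_{E,p}$ for all large $p$. Serre asked whether ``large'' can be made independent of $E$. In its strong form, the question asks for a bound depending only on $[K:\QQ]$.

Over $\QQ$ the open case is that of the normalizer of a nonsplit Cartan subgroup. The obstacle is a sign: every newform on the corresponding modular curve has root number $-1$. Extra level structure can change these signs. We give a criterion for this to happen, valid for an arbitrary level structure, and we show that it forces uniformity in every degree.

\subsection{Statement of results}
Let $G\subseteq\GZ$ be an open subgroup containing the scalars. Choose $M$ such that $G$ is the preimage of its reduction $G(M)$, and put
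\begin{equation}\label{E:eps}
\varepsilon(G):=\frac1{M^4}\sum_{c\mid M}c^2\prod_{\ell\mid M,\ \ell\nmid c}(1-\ell^{-2})^{-1}\sum_{g\in G(M)}e^{2\pi i\tr(g)/c}.
\end{equation}

\begin{theorem}\label{T:main}
Suppose that $\varepsilon(G)\ne1$. There is a constant $C$, depending only on $G$, with the following property. Let $E$ be a non-CM elliptic curve over $K=\QQ(j_E)$, let $d=[K:\QQ]$, and assume that
\begin{itemize}
\item[(i)] $\rho_E(G_K)\subseteq G$ in some basis, and
\item[(ii)] $E$ is not isogenous over $\Qbar$ to any of its other Galois conjugates.
\end{itemize}
Then $\rho_{E,p}(G_K)$ lies in no normalizer of a nonsplit Cartan subgroup if $p>Cd^2$, and it contains $\SL_2(\FF_p)$ if $p>Cd^4$. The index of $\rho_E(G_K)$ in $\GZ$ is bounded in terms of $G$ and $d$.
\end{theorem}

\begin{remark}
This falls short of a full answer to Serre's question, since $\varepsilon(\GZ)=1$. Condition (ii) cannot be dropped without answering that question, because every elliptic curve acquires a $2$-isogeny over an extension of degree at most $3$.
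\end{remark}

The sum is easy to evaluate. In particular, one exceptional prime usually bounds all the others.

\begin{corollary}\label{C:examples}
The conclusions of Theorem~\ref{T:main} hold for the non-CM curves $E/\QQ(j_E)$ that satisfy (ii) and belong to either of the following classes.
\begin{itemize}
\item[(a)] For a fixed prime $\ell\ge7$, the projective image of $\rho_{E,\ell}$ does not contain $\PSL_2(\FF_\ell)$ and is not the full normalizer of a nonsplit Cartan subgroup.
\item[(b)] For a fixed squarefree $D>1$ with $D\equiv1\pmod4$, the discriminant of $E$ is $D$ times a square.
\end{itemize}
\end{corollary}

The proof also allows level structures that involve Atkin--Lehner involutions. This gives the following result, in which condition (ii) fails.

\begin{theorem}\label{T:Qcurves}
Let $K$ be a real quadratic field. Let $E/K$ be a non-CM elliptic curve that is linked to its conjugate by an isogeny of squarefree degree $N>1$. Suppose that $N$ is composite, or is a prime that splits in $K$. Then $\rho_{E,p}$ is surjective for all $p$ larger than a constant depending only on $K$.
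\end{theorem}

Here is the plan. An exceptional prime gives a rational divisor $D$ on a modular curve. By the theorem of Kolyvagin and Logachev, $D$ is killed by the Hecke operator whose eigenvalues are the central $L$-values. We pair this relation with $D$ under the N\'eron--Tate pairing. In the nonsplit case the diagonal terms contribute a nonzero multiple of $1-\varepsilon(G)$. To bound the other terms, we show that each is at most slightly positive, and that the functional equation determines a long sum of them with positive weights. Together these two facts leave no room for large negative terms.

\subsection{Related results}
Over $\QQ$, the Borel and split Cartan cases were settled by Mazur \cite{Ma78} and by Bilu and Parent \cite{BP}. Darmon and Merel \cite{DM} introduced the use of an auxiliary isogeny to change signs in the nonsplit case. Lemos \cite{Le1,Le2} deduced uniformity for curves over $\QQ$ with a rational isogeny or a split Cartan structure.

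Ellenberg \cite{El} and Le Fourn \cite{LF} treated $\QQ$-curves over imaginary quadratic fields. For real quadratic fields there are results under further hypotheses: an extra level structure \cite{Le2}, or a prime of potentially multiplicative reduction \cite{PV}. These arguments use a formal immersion at a cusp, and the curves with integral $j$-invariant then need separate treatment. We need neither step.

Turcas \cite{Tu} deduces strong uniformity for all non-CM curves from the Bombieri--Lang conjecture. He also reports \cite[\S1.4]{Tu} that in December 2026 Alp\"oge announced proofs of that conjecture, and of a bound $Cd^4$ in Serre's question, with the proofs omitted. That bound would contain our results, apart from the exponent $2$ in the nonsplit case. Nothing below depends on the announcement.

Several of our tools are borrowed. Corollary~\ref{C:Mumford} is a version of Mumford's gap principle \cite{Mu} that is uniform in the level. Playing rank zero against heights goes back to Demjanenko and Manin, and Parent \cite{Pa} did it by Arakelov theory for quadratic points on $X_0(p)$. The modular generating series of heights of Hecke translates comes from Gross and Zagier \cite{GZ}. The final appeal to an isogeny estimate follows \cite{BP}.

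\subsection{Notation and conventions}
Let $\Af$ be the ring of finite adeles, and $\Af^p$ its prime-to-$p$ part. For a compact open subgroup $U\subset\PGL_2(\Af)$, let $\tilde U$ be its preimage in $\GL_2(\Af)$. Let $X_U/\QQ$ be the compactified modular curve of level $U$, which need not be geometrically connected. Its noncuspidal complex points form
\[
\PGL_2(\QQ)\backslash\big((\CC-\RR)\times\PGL_2(\Af)\big)/U .
\]
A point $[\tau,g]$ is \emph{non-CM} if $\tau$ is not quadratic. Two points are \emph{isogenous} if they can be written with the same $\tau$. The points isogenous to a given non-CM point correspond bijectively to $\PGL_2(\Af)/U$.

On a modular curve with Jacobian $J$, we identify a point $x$ with the class of $x-c$ in $J(\Qbar)\otimes\RR$, where $c$ is a cusp on the same component. By the Manin--Drinfeld theorem the choice of $c$ does not matter. The N\'eron--Tate pairing $\ip{\ }{\ }$ is normalized as minus the arithmetic intersection pairing, and $\|x\|^2=\ip xx$. It is Galois invariant, and pullback is adjoint to pushforward.

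Throughout, $p$ is a large prime and $H\subset\PGL_2(\FF_p)$ is a Borel subgroup or a nonsplit Cartan subgroup. We put $q=p$ in the first case and $q=p^2$ in the second, so that $H$ has index $\asymp q$. The constants $C,c>0$ and all implied constants may depend on the fixed auxiliary data. They never depend on $p$, on the points considered, or on the degrees of these points.

\section{Some potential theory}
This section estimates the height pairing uniformly in $p$. Fix $M\ge7$. Let $X^0=X(M)$ be the connected modular curve of full level $M$ over $\Qbar$; its genus $g_0$ is at least $2$. Let $\varpi\colon X^0_H\to X^0$ be the connected cover obtained by adding an $H$-structure. Write $n$ and $n_0$ for the degrees of $j$ on $X^0_H$ and $X^0$, so that $n\asymp q$. Write $h(x)$ for the Weil height of $j(x)\in\mathbb P^1(\Qbar)$.

\subsection{Green's functions}
Sums over places $v$ are taken in a sufficiently large number field, with the usual weights. At finite places we use potential theory on Berkovich curves \cite{Th,Zh}. Let $\mu_v$ be the probability measure obtained by pulling back along $j$ the Haar measure of $|j|=1$ if $v\mid\infty$, and the Gauss point otherwise. Let $g_v(x,y)$ be the symmetric Green's function of $\mu_v$ on $X^0_H$. It equals $+\infty$ on the classical points of the diagonal and has $\mu_v$-mean zero. Since $j^*(\infty)$ is cuspidal, the arithmetic Hodge index theorem gives
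\begin{equation}\label{E:hodge}
\ip xy=\frac{h(x)+h(y)}n-\sum_v g_v(x,y)\qquad(x\ne y).
\end{equation}
Green's functions are compatible with covers. For instance, if $g^0_v$ is the Green's function of $X^0$, then
\begin{equation}\label{E:push}
g^0_v(\varpi x,y_0)=\sum_{y\in\varpi^*y_0}g_v(x,y).
\end{equation}
Put $c_v=\log p$ if $v\mid p\infty$, put $c_v=1$ if $v\mid M$, and put $c_v=0$ otherwise. Then $\sum_vc_v\ll\log p$.

\begin{lemma}\label{L:lower}
We have $g_v(x,y)\ge-Cc_v/q$ for all $v$, $x$ and $y$.
\end{lemma}
\begin{proof}
By compatibility with covers, it suffices to prove that $g_v\ge-Cc_v/p^3$ on $X(Mp)$. Off the support of $\mu_v$ the function $g_v$ is superharmonic in each variable. So we may assume that both points lie in that support.

Let $v\mid\infty$. Let $k_t$ be the hyperbolic heat kernel and $A\asymp p^3$ the area. The hyperbolic Green's function is
\[
g^{\rm hyp}=2\pi\int_0^\infty(k_t-1/A)\,dt .
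\]
On $|j|=1$ we have $k_1(x,x)\ll1$, by comparison with level one. Selberg's bound $\lambda_1\ge3/16$ therefore gives $|k_t(x,y)-1/A|\ll e^{-3t/16}$ for $t\ge1$. We use this for $t\ge20\log p$, and we use $k_t\ge0$ for smaller $t$. The result is $g^{\rm hyp}\ge-C\log p/p^3$.

Next,
\[
g_v(x,y)=g^{\rm hyp}(x,y)-\phi(x)-\phi(y)+\int\phi\,d\mu_v,\qquad \phi(x)=\int g^{\rm hyp}(x,z)\,d\mu_v(z).
\]
The function $\phi$ is the corresponding function of level one divided by $\deg j$. Hence $\phi=O(p^{-3})$ on $|j|=1$, and the claim follows.

Now let $v$ lie over a prime $\ell$. We use the regular model of $X(Mp)$ over $\ZZ[\zeta_{Mp}]$, which is finite over the $j$-line \cite[Ch.~10 and Thm.~13.7.6]{KM}. If $\ell\nmid Mp$, the fiber is smooth, $\mu_v$ is a point mass, and $g_v$ vanishes at that point. Otherwise the fiber is reduced, and its $r$ components all pass through each of its $s$ supersingular points.

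The support of $\mu_v$ is the set of these components. On this set, $g_v$ is the Green's function of the network in which components $F\ne F'$ are joined with conductance $e(F\cdot F')/\log\ell$. Here $e$ is the ramification index of $\ell$ in $\QQ(\zeta_{Mp})$. So $|g_v|$ is at most the largest effective resistance, which is at most $2\log\ell/(rse)$. If $\ell\mid M$, then $s\gg p^3$. If $\ell=p$, then $r=p+1$, $s\gg p$ and $e=p-1$.
\end{proof}

\begin{corollary}\label{C:Mumford}
For $x\ne y$ on $X^0_H$ we have $\ip xy\le(h(x)+h(y)+C\log p)/n$.
\end{corollary}

For upper bounds on $g_v$ we work in discs. If $\Omega$ is an open disc with a coordinate $|t|<1$, let $g_\Omega$ be its Dirichlet Green's function, extended by zero.

\begin{lemma}\label{L:discs}
For each $v$, every point $x_0\in X^0(\CC_v)$ lies in a disc $\Omega$ with the following properties.
\begin{itemize}
\item[(i)] $|g^0_v(x_0,y_0)-g_\Omega(x_0,y_0)|\le Cc_v$ for all $y_0$.
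\item[(ii)] $\varpi^{-1}\Omega$ is a disjoint union of discs, called sheets, with coordinates $s$ such that $s^e=t$. Either $\Omega$ contains no cusp and $e=1$, or $t$ is a multiple of the Tate parameter at a cusp and $e\in\{1,p\}$.
\item[(iii)] If $x$ lies over $x_0$ in the sheet $\Omega'$, then for all $y_0$,
\[
\sum_{y\in\varpi^*y_0}|g_v(x,y)-g_{\Omega'}(x,y)|\le Cc_v .
\]
\end{itemize}
On the diagonal, the differences are defined by continuity.
\end{lemma}
\begin{proof}
If $v\mid\infty$, choose finitely many coordinate discs of the two types in (ii) whose halves $|t|<1/2$ cover $X^0(\CC)$. Take one whose half contains $x_0$. If $v$ is finite and $|j(x_0)|>1$, take the Tate disc containing $x_0$.

Suppose that $v$ is finite and $|j(x_0)|\le1$. If $v\nmid p$, remove from $X^0$ a fixed skeleton containing the support of $\mu_v$, and take the component of $x_0$. For $v\nmid M$ this is the residue disc. The $p$-torsion of the universal curve is \'etale on the model, so it is constant on this disc.

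If $v\mid p$, take the disc of radius $|p|^3$ about $x_0$ inside its residue disc. Modulo $p^3$ the universal curve is constant there. So a $p$-torsion point at $x_0$ extends to a section $P$ such that $pP$ lies in the formal group at level $p^3$. Multiplication by $p$ maps level $p^2$ onto level $p^3$. Hence $P$ can be corrected to a $p$-torsion section, and the cover splits.

In every case (i) and (ii) hold. For (iii), we claim that each difference $g_v(x,y)-g_{\Omega'}(x,y)$ is at least $-Cc_v/q$. Outside $\Omega'$ this is Lemma~\ref{L:lower}. Inside $\Omega'$ the difference is harmonic in $y$, apart from a potential of $\mu_v$ of size $O(1/q)$ when $v\mid\infty$. So the claim follows from the minimum principle. There are $O(q)$ differences, and by \eqref{E:push} their sum is the quantity bounded in (i). This gives (iii).
\end{proof}

\subsection{Heights on $X^0_H$}
\begin{proposition}\label{P:norm}
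For noncuspidal $x\in X^0_H(\Qbar)$ we have
\[
c\,h(x)-C\log p\le\|x\|^2\le C(h(x)+\log p).
\]
\end{proposition}
\begin{proof}
Put $x_0=\varpi x$ and $h=h(x)$. From $\|x_0\|^2=\ip x{\varpi^*x_0}$ and \eqref{E:hodge} we get
\[
\|x\|^2=\|x_0\|^2-\frac{2h}{n_0}+\frac{2h}n+\sum_v\ \sum_{y\in\varpi^*x_0,\ y\ne x}g_v(x,y).
\]
On the fixed curve $X^0$ we have $\|x_0\|^2=2g_0h/n_0+O(\sqrt h+1)$. Since $g_0\ge2$, the lower bound follows from Lemma~\ref{L:lower}.

For the upper bound, apply Lemma~\ref{L:discs}(iii). The only other points of the fiber in the sheet of $x$ have coordinates $\zeta s(x)$ with $\zeta^e=1$. So the inner sum is $\ll\log^+|j(x)|_v+c_v$.
\end{proof}

Now fix a multiple $M'$ of $M$ and put $X'=X(M')$. Let $\pi_1\colon X'\to X^0$ be the natural map. Let $\pi_2\ne\pi_1$ be a second map, induced by $\tau\mapsto\alpha\tau$ with $\alpha\in\GL_2(\QQ)^+$. For large $p$, the two pullbacks of the universal curve are linked by an isogeny of degree prime to $p$. So both maps lift to maps $X'_H\to X^0_H$.

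\begin{proposition}\label{P:fixed}
For non-CM $x\in X'_H(\Qbar)$ with $h=h(x)\ge\log p$, we have
\[
|\ip{\pi_1x}{\pi_2x}|\ll h/\sqrt q+\sqrt{h\log p}.
\]
\end{proposition}
\begin{proof}
The upper bound on $\ip{\pi_1x}{\pi_2x}$ is Corollary~\ref{C:Mumford}. For the lower bound, let $Z_0\subset X'$ consist of the cusps and the points where $\pi_1=\pi_2$. Define $Z\subset X'_H$ in the same way.

The set $Z_0$ is finite. At each of its noncuspidal points, the isogeny above is a fixed nonscalar endomorphism. For large $p$ it is nonscalar modulo $p$, so it fixes at most two cosets of $H$. Thus $Z$ consists of $O(\sqrt q)$ cusps and $O(1)$ other points, all of bounded height.

We use primes for Green's functions on $X'$ and $X'_H$. We also set $c_v=1$ at a sufficiently large fixed finite set of finite places. We claim that $u:=g_v(\pi_1x,\pi_2x)$ satisfies
\begin{equation}\label{E:local}
u\le C\max_{z\in Z}\max\{g'_v(x,z),0\}+Cc_v .
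\end{equation}
We may assume that $u$ exceeds a large multiple of $c_v$. Let $x_0\in X'$ be the image of $x$. By \eqref{E:push} and Lemma~\ref{L:lower}, $g^0_v(\pi_1x_0,\pi_2x_0)\ge u-Cc_v$. The left side is a Weil function on $X'$ for a divisor supported in $Z_0$. Hence some $z_0\in Z_0$ satisfies $g'_v(x_0,z_0)\ge cu-Cc_v$.

It follows that $x_0$ lies in a disc about $z_0$ which is contained in the disc of Lemma~\ref{L:discs} for $z_0$, and which each $\pi_i$ maps into the disc for $\pi_iz_0$. At $p$, and at the places with $c_v=0$, this uses that the $\pi_i$ extend to the smooth models. At infinity we use half discs, and we choose discs without cusps when $z_0$ is not a cusp. Since $u$ is large, Lemma~\ref{L:discs}(iii) shows that $\pi_1x$ and $\pi_2x$ lie in the same sheet.

\smallskip\noindent\emph{Case 1: $z_0$ is not a cusp.} Let $z$ be the point over $z_0$ in the sheet of $x$. Then $\pi_1z$ and $\pi_2z$ lie in the same sheet and over the same point. So they are equal, and $z\in Z$. By Lemma~\ref{L:discs}, $g'_v(x,z)\ge g'_v(x_0,z_0)-Cc_v$. This gives \eqref{E:local}.

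\smallskip\noindent\emph{Case 2: $z_0$ is a cusp.} Let $z$ be the cusp in the sheet of $x$, and let $s$ be the Tate parameter of $x$ there. Then $\pi_ix$ has Tate parameter $\zeta_is^{r_i}$. Here the $r_i$ are bounded positive integers, and the $\zeta_i$ are roots of unity whose orders divide a fixed multiple of $p$. Since $\pi_1\ne\pi_2$, we have $(\zeta_1,r_1)\ne(\zeta_2,r_2)$. At infinity we also have $1-|s|\gg1/p$. Therefore
\[
u\le-\log|\zeta_1s^{r_1}-\zeta_2s^{r_2}|+Cc_v\le-C\log|s|+Cc_v\le Cg'_v(x,z)+Cc_v .
\]
This proves \eqref{E:local}.

\smallskip
By Lemma~\ref{L:lower}, the maximum in \eqref{E:local} is at most $\sum_{z\in Z}(g'_v(x,z)+Cc_v/q)$. Summing over $v$ and using \eqref{E:hodge}, we obtain
\[
-\ip{\pi_1x}{\pi_2x}\le C\sum_{z\in Z}\big(|\ip xz|+h/q\big)+C\log p .
\]
For a cusp $z$ we have $\ip xz=0$. For the other $z$, Proposition~\ref{P:norm} gives $|\ip xz|\le\|x\|\,\|z\|\ll\sqrt{h\log p}$.
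\end{proof}

\subsection{Hecke orbits}
Fix a compact open subgroup $U\subset\PGL_2(\Af)$. For large $p$ it has $\PGL_2(\ZZ_p)$ as a direct factor. Let $X$ be the modular curve obtained by replacing this factor with the preimage of $H$. From now on, $h(x)\ge1$ denotes a fixed ample Weil height of the image of $x\in X$ in $X_U$.

For $g\in\GL_2(\Af^p)$, let $[g]$ be the Hecke correspondence of $UgU$ divided by its degree. It acts on $J(\Qbar)\otimes\RR$ with norm at most $1$. The notation $o(\cdot)$ refers to $p\to\infty$ and is uniform in the points.

\begin{corollary}\label{C:X}
Let $x\in X(\Qbar)$ be non-CM, with $h=h(x)\ge q^{1/8}$.
\begin{itemize}
\item[(i)] If $y\ne x$, then $\ip xy\le C(h+h(y))/q$.
\item[(ii)] If $g$ is fixed and $y\ne x$ occurs in $[g]x$, then $\ip xy=o(h)$.
\item[(iii)] $\|x\|^2\asymp h$.
\end{itemize}
\end{corollary}
\begin{proof}
Points on different geometric components are orthogonal. Each component is the compactification of $\Gamma\backslash(\mathfrak H\times\PGL_2(\FF_p)/H)$, where $\mathfrak H$ is the upper half plane. The group $\Gamma\subset\PGL_2(\QQ)^+$ is independent of $p$, and it contains the image of some $\Gamma(M)$ with finite index. So the component is covered by $X^0_H$ with bounded degree.

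If $\tilde x$ is one lift of $x$, then $\ip xy=\sum_{\tilde y}\ip{\tilde x}{\tilde y}$, summed over the lifts of $y$. Now (i) follows from Corollary~\ref{C:Mumford}. The lifts of $x$ and of the points of $[g]x$ on this component are obtained from $\tilde x$ by matrices in finitely many cosets $\Gamma(M)\alpha$, independent of $p$. So (ii) and (iii) follow from Propositions~\ref{P:fixed} and~\ref{P:norm}.
\end{proof}

\section{Some harmonic analysis}
The curve $X$ has an involution $w$, defined over $\QQ$, which commutes with every $[g]$. It is the Atkin--Lehner involution at $p$ if $H$ is a Borel subgroup. It comes from the normalizer of $H$ if $H$ is a Cartan subgroup. Put $Y=\sqrt q$.

\subsection{A functional equation}
The differentials on $X$ decompose according to the weight $2$ cuspidal representations $\pi$ of $\PGL_2$. Call $\pi$ \emph{old} if $\pi_p$ is unramified, and \emph{new} otherwise. This splits $J(\Qbar)\otimes\RR$ into orthogonal old and new parts.

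\begin{lemma}\label{L:new}
\begin{itemize}
\item[(i)] If $\pi$ is new, then $\pi_p$ has conductor $q$, and $w$ acts on the $\pi$-component by the root number of $\pi_p$.
\item[(ii)] The old part of a point $x$ has squared norm $O(h(x)/q)$.
\end{itemize}
\end{lemma}
\begin{proof}
For a Borel subgroup, (i) is Atkin--Lehner theory. For a Cartan subgroup it is the local form of Chen's isogeny. Indeed, the identities between permutation representations in \cite{dSE} show two things about a ramified $\pi_p$. It has an $H$-invariant vector, unique up to scaling, exactly when its conductor is $p^2$. This vector is fixed by the normalizer exactly when the Atkin--Lehner eigenvalue is $1$.

For (ii), let $\beta\colon X\to X_U$ be the projection. On the fixed curve $X_U$, the points $\beta x$ and $\beta wx$ have squared norm $O(h(x)+\log p)$, and this is $O(h(x))$ for the points with $h(x)\ge q^{1/8}$ that we consider. In the Cartan case the old part is the image of $\beta^*$, and $\beta_*\beta^*=p(p-1)$. In the Borel case it is the sum of the images of $\beta^*$ and $w\beta^*$. Here $\beta_*\beta^*=p+1$, and $\beta_*w\beta^*=T_p$ has norm at most $2\sqrt p$. The bound follows in both cases.
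\end{proof}

Let $\psi$ be a character of $\Af$ with kernel $\Zhat$, and let $\bar g$ be the adjugate of a matrix $g$. For a locally constant, compactly supported function $\Phi$ on $\ML_2(\Af)$, put
\[
\Phi^\sharp(g)=\int_{\ML_2(\Af)}\Phi(g')\psi(\tr(\bar gg'))\,dg',\qquad
\delta_U(\Phi)=\int_{\tilde U}\Phi(g)\,|\det g|\,d^\times g .
\]
The Haar measures give volume $1$ to $\ML_2(\Zhat)$ and to $\GZ$. The indicator function $\Phi_0$ of $\ML_2(\Zhat)$ satisfies $\Phi_0^\sharp=\Phi_0$. For large $p$, a fixed $\Phi$ has the same factor at $p$ as $\Phi_0$. We drop this factor and define
\begin{align*}
\Theta_\Phi(t)&=\int_{\GL_2(\Af^p)}\Phi(g)\exp\Big(\frac{-2\pi t}{Y|\det g|}\Big)[g]\,d^\times g,\\
\Lambda_\Phi&=\frac{2\pi}Y\int_1^\infty\Theta_\Phi(t)\,dt=\int_{\GL_2(\Af^p)}\Phi(g)|\det g|\exp\Big(\frac{-2\pi}{Y|\det g|}\Big)[g]\,d^\times g .
\end{align*}
Write $\Theta=\Theta_{\Phi_0}$. We extend the height pairing $\CC$-bilinearly.

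Let $O(x)$ be the prime-to-$p$ Hecke orbit of a non-CM point $x$. If $y\in O(x)$ is the translate of $x$ by $g$, let $m(y)=|\det g|^{-1}$, where $g$ is scaled to be integral and primitive. This is well defined up to a bounded factor, and we fix one value for each $y$. There are $O(T^2)$ points with $m(y)\le T$. Also $h(y)\ll h(x)+\log m(y)$, by the behavior of heights under isogeny.

Write $\Theta(t)x=\sum\theta_t(y)\,y$ and $\Lambda_\Phi x=\sum\lambda_\Phi(y)\,y$. Integrating first over the center gives
\begin{equation}\label{E:coef}
\sum_{a\ge1,\ p\nmid a}e^{-Cta^2m(y)/Y}\ll\theta_t(y)\ll\sum_{a\ge1}e^{-cta^2m(y)/Y},\qquad
|\lambda_\Phi(y)|\ll\frac{e^{-cm(y)/Y}}{m(y)} .
\end{equation}
In particular $\sum\theta_t(y)\ll_tq$ and $\sum|\lambda_\Phi(y)|\ll Y$. By dominated convergence,
\begin{equation}\label{E:diag}
\lambda_\Phi(x)=\delta_U(\Phi)+o(1).
\end{equation}
For the rest of this section, all the points $x,x'$ are non-CM, with heights at least $q^{1/8}$ and comparable to a number $h$.

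\begin{lemma}\label{L:FE}
\begin{itemize}
\item[(i)] For fixed $t>0$, we have $\ip x{\Theta(t)x'}+t^{-2}\ip x{w\Theta(1/t)x'}=O_t(h)$.
\item[(ii)] If $D$ is a sum of $k$ such points and is defined over $\QQ$, then
\[
\ip D{\Lambda_\Phi D}-\ip D{w\Lambda_{\Phi^\sharp}D}=O(k^2h/Y).
\]
\end{itemize}
\end{lemma}
\begin{proof}
The old parts contribute at most the stated errors, by Lemma~\ref{L:new}(ii) and \eqref{E:coef}. The algebra $\operatorname{End}_\QQ(J)\otimes\CC$ acts faithfully on differentials. So we may compute the operators on each new $\pi$. Let $f$ be its newform.

Put $\Theta^*_\Phi=\Theta_\Phi$ if $q=p^2$, and $\Theta^*_\Phi(t)=\sum_{i\ge0}(-w)^i\Theta_\Phi(p^it)$ if $q=p$. This restores the Euler factor at $p$. The added terms change the operators in (i) and (ii) by $O(e^{-cY})$, with $c$ depending on $t$ and $\Phi$, which is negligible. The Mellin transform is
\[
\mathcal Z(\Phi,s)=\int_0^\infty\Theta^*_\Phi(t)\,t^{s-1}dt=(Y/2\pi)^s\,\Gamma(s)\,L(f,s)\,P_\Phi(s),
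\]
where $P_\Phi(s)$ is the prime-to-$p$ zeta integral $\int\Phi(g)|\det g|^s[g]\,d^\times g$ divided by the corresponding Euler product.

By \cite[Thm.~13.1]{JL}, $P_\Phi$ is a finite Dirichlet series, and $P_{\Phi^\sharp}(2-s)$ is $P_\Phi(s)$ times the local epsilon factors away from $p\infty$. The root number at infinity is $-1$. The functional equation of $L(f,s)$ and Lemma~\ref{L:new}(i) therefore give $\mathcal Z(\Phi,s)=-w\mathcal Z(\Phi^\sharp,2-s)$. By Mellin inversion,
\[
\Theta^*_\Phi(t)=-t^{-2}\,w\,\Theta^*_{\Phi^\sharp}(1/t).
\]
Taking $\Phi=\Phi_0$ proves (i).

For (ii), split the integral $\mathcal Z(\Phi,1)$ at $t=1$. Up to the negligible terms, $\Lambda_\Phi-w\Lambda_{\Phi^\sharp}$ acts on $\pi$ as $L(f,1)P_\Phi(1)$. If $L(f,1)=0$, this is zero. If $L(f,1)\ne0$, the abelian variety attached to $f$ has rank zero over $\QQ$ (\cite{KL}, \cite[Cor.~14.3]{Ka}). Then the $\pi$-component of $D$ is zero.
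\end{proof}

\subsection{Positivity}
\begin{proposition}\label{P:key}
Fix $\Phi$. Then
\begin{itemize}
\item[(i)] $\ip x{\Lambda_\Phi x}=\delta_U(\Phi)\|x\|^2+o(h)$;
\item[(ii)] $\ip x{\Lambda_\Phi wx}=o(h)$;
\item[(iii)] $\ip x{\Lambda_\Phi x'}=O(q^{-1/4}h)$ if $x'\notin O(x)\cup O(wx)$.
\end{itemize}
\end{proposition}
\begin{proof}
Expand the identity of Lemma~\ref{L:FE}(i) as a sum over $y\in O(x')$. Its coefficients are nonnegative. Every pairing in it is at most $C(h+\log m(y))/q$, by Corollary~\ref{C:X}(i), except for $\ip xx$ if that occurs. By \eqref{E:coef}, the weighted sum of these upper bounds is $O_t(h)$. We may therefore pass to absolute values at a cost of $O_t(h)$.

In the situation of (iii) the term $\ip xx$ does not occur, and we get
\begin{equation}\label{E:off}
\sum_{y\in O(x')}\theta_t(y)\,|\ip xy|\ll_th .
\end{equation}
For $x'=x$ it occurs once, with coefficient $\theta_t(x)\ll\sqrt{Y/t}$. So
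\begin{equation}\label{E:on}
\sum_{y\in O(x),\ y\ne x}\theta_t(y)\,|\ip xy|+t^{-2}\sum_{y\in O(x)}\theta_{1/t}(y)\,|\ip x{wy}|\le C\sqrt{Y/t}\;h+O_t(h),
\end{equation}
where $C$ is independent of $t$.

Choose a small fixed $t_0$. Treating $m(y)\le Y$ and $m(y)>Y$ separately in \eqref{E:coef}, we find
\begin{equation}\label{E:compare}
|\lambda_\Phi(y)|\ll\theta_{t_0}(y)\big/\sqrt{Y\,m(y)} .
\end{equation}
Now (iii) follows from \eqref{E:off}.

For (i) and (ii), fix a large $m_0$. Use \eqref{E:compare}, and use \eqref{E:on} with $t=t_0$ and with $t=1/t_0$. For large $p$ this shows that the terms with $m(y)>m_0$ contribute $O(h/\sqrt{m_0})$ to either pairing.

A bounded number of terms remain. In (i), those with $y\ne x$ are $o(h)$ by Corollary~\ref{C:X}(ii), and the term $y=x$ is given by \eqref{E:diag}. In (ii), we have $\theta_{1/t}(y)\gg\sqrt{tY/m_0}$ for each of them. So \eqref{E:on} gives
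\[
|\ip x{wy}|\le C\,t\sqrt{m_0}\;h+O_{t,m_0}(h/\sqrt Y).
\]
This is $o(h)$, because $t$ may be taken arbitrarily small. Finally let $m_0\to\infty$.
\end{proof}

\section{Some arithmetic}
\subsection{The adelic representation}
\begin{definition}
A compact open subgroup $U\subset\PGL_2(\Af)$ is \emph{suitable} if $\delta_U(\Phi^\sharp)\ne\delta_U(\Phi)$ for some $\Phi$.
\end{definition}

Let $x_0\in X_U(\Qbar)$ be non-CM, with field of definition $F$. For large $p$, the points over $x_0$ with full projective level $p$ structure form a $\PGL_2(\FF_p)$-torsor. This defines a representation $r_p\colon G_F\to\PGL_2(\FF_p)$. Lift $x_0$ to level $U\cap\PGL_2(\Zhat)$. This gives an elliptic curve $E$ over an extension of $F$ of bounded degree, and over that extension $r_p$ is the projectivization of $\rho_{E,p}$.

\begin{theorem}\label{T:general}
Let $U$ be suitable. There is a constant $C$ with the following property. Let $x_0\in X_U(\Qbar)$ be a non-CM point of degree $d$ whose conjugates are pairwise nonisogenous. If $p>Cd^2$, the image of $r_p$ lies in no normalizer of a nonsplit Cartan subgroup. If $p>Cd^4$, it contains $\PSL_2(\FF_p)$.
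\end{theorem}
\begin{proof}
Suppose that the image does not contain $\PSL_2(\FF_p)$. Inertia at $p$ excludes the groups $A_4$, $S_4$ and $A_5$ once $p\gg d$ \cite[p.~36]{Ma77}. By Dickson's classification, we are in one of two cases.

\smallskip\noindent\emph{Case 1: the image normalizes a nonsplit Cartan subgroup.} Let $H$ be that subgroup. Over $x_0$ there is a $G_F$-stable pair $\{x,wx\}\subset X$.

\smallskip\noindent\emph{Case 2: the image fixes a line or a pair of lines.} Let $H$ be a Borel subgroup. Over $x_0$ there is a $G_F$-stable set of one or two points of $X$.

\smallskip
We must show that $q\ll d^4$ in both cases. Suppose instead that $q/d^4$ is large. Let $D$ be the sum of the distinct conjugates of the points just found. It is defined over $\QQ$ and has degree $k\le2d$. Its points have height $h=h(x_0)$.

We use the isogeny estimate of Gaudron and R\'emond \cite{GR}, in the form \cite[Thm.~5.2]{LF}. It concerns a non-CM curve $E$ over a field of degree $d'$. Up to an absolute constant, it bounds $p$ in the Borel case, and $p^2$ in the case of a Cartan normalizer, by
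\[
d'^2\,(1+h(j_E)+\log d')^2 .
\]
Here $d'\ll d$, so $h\gg q^{1/4}$. The results of Section~3 therefore apply to the points of $D$.

Let $x,x'$ be points of $D$ with $x'\notin\{x,wx\}$. We claim that $x'\notin O(x)\cup O(wx)$. If they lie over different conjugates of $x_0$, they are not even isogenous. Otherwise we are in Case 2, and they are given by different lines. Their cosets at $p$ are then distinct, and are not exchanged by $w$. This proves the claim.

In Case 1 we have $wD=D$. Lemma~\ref{L:FE}(ii) and Proposition~\ref{P:key} give
\[
\big(\delta_U(\Phi)-\delta_U(\Phi^\sharp)\big)\sum_{x\in D}\|x\|^2=o(kh)+O(k^2q^{-1/4}h).
\]
Choose $\Phi$ so that the first factor is nonzero.

In Case 2 the divisors $D$ and $wD$ are disjoint. So the same estimate holds with first factor $\delta_U(\Phi)$, and we take $\Phi=\Phi_0$.

In both cases the left side has size $\gg kh$, by Corollary~\ref{C:X}(iii). This is a contradiction when $q/d^4$ is large.
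\end{proof}

\begin{lemma}\label{L:eps}
Let $G\subseteq\GZ$ be an open subgroup containing the scalars, with image $U$ in $\PGL_2(\Af)$. If $\varepsilon(G)\ne1$, then $U$ is suitable.
\end{lemma}
\begin{proof}
Let $S$ be the set of primes dividing $M$, and let $G_S$ be the projection of $G$ to these primes. Let $\Phi$ be the indicator function of $G_S\times\prod_{\ell\notin S}\ML_2(\ZZ_\ell)$. The group $G_S$ is stable under $g\mapsto\bar g$. Hence
\[
\frac{\delta_U(\Phi^\sharp)}{\delta_U(\Phi)}=\sum_{z\in\QQ_S^*/\ZZ_S^*}|z|^2\int_{G_S}\psi(z\tr g)\,dg .
\]
The integral vanishes unless the denominator $c$ of $z$ divides $M$. Collecting the terms with a given $c$ yields \eqref{E:eps}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The curve $E$ gives a point $x_0\in X_U(K)$, whose field of definition is $K=\QQ(j_E)$. A subgroup of $\GL_2(\FF_p)$ whose projective image contains $\PSL_2(\FF_p)$ contains $\SL_2(\FF_p)$, for $p\ge5$. So the statements about $\rho_{E,p}$ follow from Theorem~\ref{T:general} and Lemma~\ref{L:eps}.

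The passage to the index is standard. Let $P$ be the product of the primes up to $\max(5,Cd^4)$, and let $\Gamma=\rho_E(G_{K(E[P])})$. For $p\nmid P$, the image of $\Gamma$ modulo $p$ still contains $\SL_2(\FF_p)$. Hence $\Gamma\supseteq\prod_{p\nmid P}\SL_2(\ZZ_p)$, by \cite[IV, \S3.4]{Se68}.

The image of $\Gamma$ in $\prod_{\ell\mid P}\GL_2(\ZZ_\ell)$ is the product of its pro-$\ell$ projections. Each projection has index bounded in terms of $P$ and $d$, by \cite{CT} and \cite{Se72}. So there are finitely many possibilities for this image, each with a commutator subgroup that is open in $\prod_{\ell\mid P}\SL_2(\ZZ_\ell)$. Thus $\Gamma\cap\SL_2(\Zhat)$ has bounded index in $\SL_2(\Zhat)$. Finally, $\det\rho_E(G_K)$ has index at most $d$ in $\Zhat^*$.
\end{proof}

\subsection{Some suitable subgroups}
We will use a matrix Gauss sum. Let $\chi$ be a primitive quadratic character modulo $m$, and let $c\mid m$. Then
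\begin{equation}\label{E:gauss}
\sum_{g\in\GL_2(\ZZ/m\ZZ)}\chi(\det g)\,e^{2\pi i\tr(g)/c}=\begin{cases}\chi(-1)\,m^2&\text{if }c=m,\\0&\text{if }c<m.\end{cases}
\end{equation}
For $c<m$ this follows from primitivity. For $c=m$, averaging over left multiplication by upper unipotent matrices leaves only the upper triangular $g$. These give $m$ times the square of the Gauss sum of $\chi$.

\begin{proof}[Proof of Corollary~\ref{C:examples}]
(a) Let $G$ be the preimage of a subgroup of $\PGL_2(\FF_\ell)$ that has order $b$ and contains $a$ elements of trace zero. Then \eqref{E:eps} simplifies to
\[
\varepsilon(G)=\frac1\ell\Big(a-\frac b{\ell+1}\Big).
\]
So $\varepsilon(G)<1$ whenever $a\le\ell$. This covers the subgroups of a Borel subgroup and of a split Cartan normalizer. It also covers the proper subgroups of a nonsplit Cartan normalizer, and the group $A_4$.

For $S_4$ and $A_5$ we have $(a,b)=(9,24)$ and $(15,60)$. The equation $\varepsilon(G)=1$ then has the roots $\ell=3,5$ and $\ell=5,9$ respectively. Hence Theorem~\ref{T:main} applies to each of the finitely many possible groups.

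(b) The Galois image lies in the Serre subgroup $H_\chi=\{g:\sgn g=\chi(\det g)\}$ of \cite{Gr}. Here $\chi$ is the even quadratic character of conductor $D$, and $\sgn$ is the sign character of $\GL_2(\FF_2)$. The indicator function of $H_\chi$ is $\frac12(1+\sgn\cdot\,\chi\circ\det)$.

The constant function contributes $1$ to \eqref{E:eps}. For $\sgn\cdot\,\chi\circ\det$ the sum factors. The factor at $2$ is $\frac14(1-3-2)=-1$, and the factor at $D$ is $\chi(-1)=1$, by \eqref{E:gauss}. So $\varepsilon(H_\chi)=0$.
\end{proof}

\begin{remark}
For the full nonsplit Cartan normalizer we have $(a,b)=(\ell+2,2\ell+2)$, so $\varepsilon=1$. This is the sign obstruction described in the introduction.
\end{remark}

\subsection{An example: real quadratic $\QQ$-curves}
\begin{proof}[Proof of Theorem~\ref{T:Qcurves}]
Since $E$ is non-CM, the kernel of the isogeny to its conjugate is defined over $K$. We obtain a point of $X_0(N)(K)$ that is sent to its conjugate by $w_N$. Only finitely many primes are degrees of isogenies over $K$ \cite[Thm.~B]{Mo}. So we may fix $N$.

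Let $K_0\subset\GZ$ be the group of level $\Gamma_0(N)$. Let $\omega\in\GL_2(\Af)$ have component $\left(\begin{smallmatrix}0&1\\\ell&0\end{smallmatrix}\right)$ at each $\ell\mid N$, and component $1$ elsewhere. Our point gives a rational point of $X_{U^+}=X_0(N)/w_N$, where $\tilde U^+=\Af^*K_0\cup\Af^*\omega K_0$.

Fix a prime $\ell\mid N$, and let $R\subset\ML_2(\ZZ_\ell)$ be the order of matrices that are upper triangular modulo $\ell$. Then $1_R^\sharp=\ell^{-1}1_{\omega^{-1}R}$. The table lists the integrals of $\Phi_\ell(g)|\det g|$ over the two local cosets, up to a common positive factor.
\[
\begin{array}{c|cc}
\Phi_\ell&\QQ_\ell^*R^*&\QQ_\ell^*\,\omega R^*\\\hline
1_{\ML_2(\ZZ_\ell)}&1&1/\ell\\
1_R&1&1/\ell\\
1_R^\sharp&1/\ell&1
\end{array}
\]

\noindent\emph{Case 1: $N$ is composite.} Take $U=U^+$. Let $\Phi$ be $1_R$ at $\ell$, and let it agree with $\Phi_0$ elsewhere. Up to a common factor, $\delta_U(\Phi)=1+1/N$ and $\delta_U(\Phi^\sharp)=1/\ell+\ell/N$. The difference is $(1-1/\ell)(1-\ell/N)\ne0$.

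\smallskip\noindent\emph{Case 2: $N=\ell$ splits in $K$.} Let $\chi$ be the character of $K$, of conductor $m$. Put $K^\pm=\{g\in K_0:\chi(\det g)=\pm1\}$ and $\tilde U=\Af^*K^+\cup\Af^*\omega K^-$.

The modular curve of level $K^+$ is $X_0(\ell)\times\operatorname{Spec}K$. Since $\chi(\ell)=1$, the coset $\omega K^-$ acts on it by $w_\ell$ on the first factor and by conjugation on the second. So $X_U$ is the twist of $X_0(\ell)$ by $w_\ell$ and $K$, and our point is a rational point of $X_U$.

Let $\Phi$ be $1_R$ at $\ell$. At the primes dividing $m$, let it be $\chi\circ\det$ on the invertible integral matrices and zero off them. Let it agree with $\Phi_0$ elsewhere. By the table and \eqref{E:gauss}, up to a common factor,
\[
\delta_U(\Phi)=1-1/\ell,\qquad\delta_U(\Phi^\sharp)=\chi(-1)(1/\ell-1).
\]
These differ because $K$ is real.

\smallskip
In both cases $U$ is suitable, and Theorem~\ref{T:general} applies with $d=1$. For large $p$, the group $r_p(G_\QQ)$ contains $\PSL_2(\FF_p)$, and so does its subgroup $r_p(G_K)$ of index at most $2$. Hence $\rho_{E,p}(G_K)\supseteq\SL_2(\FF_p)$. The determinant is surjective for $p\nmid m$, so $\rho_{E,p}$ is surjective.
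\end{proof}

\end{document}
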